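\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\def\SU{\mathrm{SU}}
\def\U{\mathrm{U}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\HH{\mathbb{H}^2}
\def\Tr{\operatorname{Tr}}
\def\Mod{\mathrm{Mod}}
\def\chit{\chi^{(2)}}
\def\B{\mathsf{b}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\G{\mathcal{G}}
\def\M{\mathfrak{M}}
\def\eps{\varepsilon}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Gauge/string duality on closed surfaces]{Wilson loops, Euler characteristics of spaces of maps, and gauge/string duality on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

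\begin{abstract}
We prove a gauge/string duality, to all orders in $1/N$, for the zero-area $\SU(N)$ Yang--Mills theory on a closed oriented surface $X$ of genus $g\geq2$. For the full non-chiral partition function, and for any product of Wilson loops, the coefficient of $N^{\chi}$ is the $L^2$-Euler characteristic of the moduli space of continuous maps to $X$ from surfaces of Euler characteristic $\chi$ bounded by the loops. In particular, the volumes of the moduli spaces of flat connections on $X$ generate the Euler characteristics of the moduli spaces of surfaces in $X$. This extends the theorem of Magee and Puder from free groups to closed surface groups. The proof rests on a new complex of subsurfaces, which we show to be contractible by means of harmonic maps.
\end{abstract}

\maketitle

\section{Introduction}

Gross and Taylor \cite{GT,GT2} proposed that two-dimensional Yang--Mills theory is a string theory: in the large $N$ expansion of its observables, the coefficient of $N^\chi$ should count maps from surfaces of Euler characteristic $\chi$ to space-time. On the torus, Lemoine and Ma\"ida \cite{LM} proved that the partition function has an asymptotic expansion whose coefficients are built from Hurwitz numbers. They pointed out what changes in higher genus. Negative powers of dimensions of representations appear, and the expansion of their sum obtained by Magee \cite{Mag} came with no topological interpretation. These powers are what remains of the partition function at zero area, which is the setting of the present paper.

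Let $X$ be a closed connected oriented surface of genus $g\geq2$, with fundamental group $\Gamma$. At zero area, the partition function of the $\SU(N)$ theory is the Witten zeta value
\[
\zeta_N=\sum_{\lambda\in\widehat{\SU}(N)}d_\lambda^{\,2-2g},
\]
where $d_\lambda$ is the dimension of the representation with highest weight $\lambda$. The Yang--Mills measure becomes the Atiyah--Bott--Goldman measure, that is, the normalised symplectic volume on the moduli space of representations $\rho:\Gamma\to\SU(N)$ \cite{Wit,Sen}. We write $\E$ for the corresponding expectation. The observables are the \emph{Wilson loops} $\Tr\rho(\gamma)$, $\gamma\in\Gamma$. We will identify every coefficient in the expansion of $\zeta_N$, and of every joint moment of Wilson loops, with an Euler characteristic of a space of maps to $X$.

\subsection{Worldsheets and their weights}

\begin{definition}
Let $\gamma=(\gamma_1,\ldots,\gamma_\ell)$, $\ell\geq0$, be loops in a surface $Y$. A \emph{worldsheet} in $Y$ with boundary $\gamma$ is a pair $(\Sigma,f)$. Here $\Sigma$ is a compact oriented surface, possibly disconnected or empty, whose boundary is identified with $\ell$ oriented circles, and $f$ is a homotopy class, relative to $\partial\Sigma$, of maps $\Sigma\to Y$ extending $\gamma$. We require that the fundamental group of each closed component of $\Sigma$ has non-abelian image.

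An isomorphism of worldsheets is an orientation-preserving diffeomorphism that respects the boundary identifications and the homotopy classes. We denote by $\Mod(f)$ the group of isotopy classes of automorphisms, that is, the stabiliser of $f$ in the mapping class group $\Mod(\Sigma)$.
\end{definition}

Let $\W(\gamma)$ be the set of isomorphism classes of worldsheets in $X$ with boundary $\gamma$. The maps may fold, pinch handles or cover $X$ with both orientations. A given $\Sigma$ usually carries infinitely many classes, and the groups $\Mod(f)$ are usually infinite. To count them we use the $L^2$-Betti numbers $b_j^{(2)}(G)\in[0,\infty]$, which are defined for every countable group \cite{CG,Luc}. Set
\[
\B(G)=\sum_{j\geq0}b_j^{(2)}(G),\qquad\text{and}\qquad \chit(G)=\sum_{j\geq0}(-1)^jb_j^{(2)}(G)\quad\text{if }\B(G)<\infty .
\]
We call $G$ \emph{acyclic} if $\B(G)=0$. When a subgroup of finite index in $G$ has a finite classifying space, $\chit(G)$ is the usual orbifold Euler characteristic. For a finite group it is $1/|G|$, the weight of a covering in Hurwitz theory.

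\begin{theorem}\label{thm:finite}
Let $\gamma_1,\ldots,\gamma_\ell$, $\ell\geq0$, be non-contractible loops in $X$. For every $(\Sigma,f)\in\W(\gamma)$, the number $\B(\Mod(f))$ is finite and $\chit(\Mod(f))$ is rational. For each value of $\chi(\Sigma)$, all but finitely many elements of $\W(\gamma)$ have an acyclic group.
\end{theorem}

We may therefore define the \emph{weight} of a worldsheet by
\[
\omega(\Sigma,f)=\chit(\Mod(f))\,N^{\chi(\Sigma)},
\]
and sums of weights are formal Laurent series in $1/N$.

\subsection{Topological expansions}

We write $u_N\sim\sum_kc_kN^{-k}$ if $u_N=\sum_{k<p}c_kN^{-k}+O(N^{-p})$ for every $p$. Our main results are the next two theorems.

\begin{theorem}\label{thm:pf}
The partition function has the expansions
\[
\zeta_N\sim\sum_{(\Sigma,f)\in\W(\varnothing)}\omega(\Sigma,f),\qquad
\log\zeta_N\sim\sum_{\substack{(\Sigma,f)\in\W(\varnothing)\\ \Sigma\text{ connected}}}\omega(\Sigma,f).
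\]
For each $d\in\Z$, the first expansion remains true if the left-hand side is restricted to $\lambda_1+\cdots+\lambda_N\equiv d\pmod N$ and the right-hand side to $\deg f=d$.
\end{theorem}

\begin{theorem}\label{thm:wilson}
For all non-contractible loops $\gamma_1,\ldots,\gamma_\ell$ in $X$,
\[
\E\big[\Tr\rho(\gamma_1)\cdots\Tr\rho(\gamma_\ell)\big]\sim\sum_{(\Sigma,f)}\chit(\Mod(f))\,N^{\chi(\Sigma)},
\]
where the sum is over the elements of $\W(\gamma)$ with no closed component.
\end{theorem}

The closed surfaces with abelian image, which we have excluded, also have a place in the duality. For a closed oriented surface $\Sigma_h$ of genus $h\geq2$, consider the homotopy quotient
\[
\M_h(X)=\mathrm{Map}(\Sigma_h,X)/\!\!/\mathrm{Diff}^+(\Sigma_h).
\]
This is the moduli space of surfaces of genus $h$ in the background $X$, in the sense of Cohen and Madsen \cite{CM}. Its components are aspherical, and $\chit(\M_h(X))$ denotes the sum of the $L^2$-Euler characteristics of their fundamental groups. By Witten's formula \cite{Wit,Sen}, the symplectic volume of the moduli space of flat $\SU(N)$ connections on $X$ is, up to explicit powers of $N$ and $2\pi$,
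\[
V_N=\big(1!\,2!\cdots(N-1)!\big)^{2-2g}\,\zeta_N .
\]

\begin{corollary}\label{cor:volume}
Let $e_N=\frac{N^2}2\log N-\frac{3N^2}4+\frac N2\log2\pi-\frac1{12}\log N+\zeta'(-1)$, where $\zeta$ is the Riemann zeta function. Then
\[
\log V_N-(2-2g)e_N\sim\sum_{h\geq2}\chit\big(\M_h(X)\big)\,N^{2-2h}.
\]
\end{corollary}

Read from left to right, the duality computes invariants of subgroups of mapping class groups. Here is one example.

\begin{corollary}\label{cor:pinch}
Let $f_h:\Sigma_h\to X$ be the map of degree one that collapses $h-g$ handles. Then $\chit(\Mod(f_h))=0$ for $g<h<3g-1$, whereas
\[
\chit(\Mod(f_{3g-1}))=(2g-2)(2^{2g}-1).
\]
\end{corollary}

\subsection{On the notion of gauge/string duality}

Gross and Taylor expand $d_\lambda^{2-2g}$ in characters of symmetric groups. They read the result as a signed count of pairs of ramified coverings with opposite orientations, decorated with so-called $\Omega$-points and joined by infinitesimal tubes. Cordes, Moore and Ramgoolam \cite{CMR}, Ramgoolam \cite{Ram} and Kimura and Ramgoolam \cite{KR} rewrote such formal series in terms of Euler characteristics of Hurwitz spaces and of variants of them. Ho\v rava \cite{Hor} and Aharony, Kundu and Sheaffer \cite{AKS} proposed path integrals over all maps which should localise on spaces of this kind. The idea that the zero-area theory computes Euler characteristics comes from these works.

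On the mathematical side, Novak \cite{Nov} treated the chiral partition function. Magee \cite{Mag,Mag2} proved that $\zeta_N$ and $\E[\Tr\rho(\gamma)]$ have asymptotic expansions, and that the latter is bounded for $\gamma\neq1$. Dahlqvist \cite{Dah} proved the convergence of Wilson loops to the master field, as well as the combinatorial formulas of \cite{GT2,KR} for the non-chiral partition function. In these formulas, the permitted singularities and their signs are read off from the character expansion. In Theorems \ref{thm:pf} and \ref{thm:wilson} the string side is defined from the homotopy type of $(X,\gamma)$ alone, and no sign or singularity is prescribed. Our results are confined to zero area: we do not treat the terms that depend on the area.

The closest earlier result is the theorem of Magee and Puder \cite{MP}, which is Theorem \ref{thm:wilson} for free groups and independent Haar unitary matrices. The weight $\omega$ is theirs, and so is the use of the Cheeger--Gromov vanishing theorem to discard cells fixed by Dehn twists. They match the cells of a complex with the terms of the Weingarten formula. For a closed surface, the relation of $\Gamma$ brings in all the irreducible representations of $\SU(N)$ at once, and there is no such formula to match.

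We cut $X$ along a separating curve and apply \cite{MP} to the two halves and to the annulus between them. On the gauge side, the halves are glued by inverting a Gram matrix. On the string side, the same inverse appears as an alternating sum over nested ways of cutting a worldsheet. Both operations must be truncated, because a cut can wind arbitrarily many times around the curve. The main point is that the truncation loses nothing: the complex of cuts with bounded winding numbers is contractible, as soon as the bound is large in terms of $\chi(\Sigma)$ (Theorem \ref{thm:contractible}).

\subsection{Organisation of the paper}

Section \ref{sec:prelim} collects what we need on $L^2$-Euler characteristics and on free groups. In Section \ref{sec:cores} we define the complex and prove that it is contractible. We use it in Section \ref{sec:enum} to enumerate worldsheets and to prove Theorem \ref{thm:finite}. Section \ref{sec:proofs} treats the gauge side and completes the proofs. A Fourier estimate is deferred to the appendix.

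\section{$L^2$-Euler characteristics and free groups}\label{sec:prelim}

\subsection{Main properties}

We use three standard facts \cite[Theorems 6.54 and 7.2]{Luc}.
\begin{itemize}
\item If $H$ has finite index in $G$, then $b_j^{(2)}(H)=[G:H]\,b_j^{(2)}(G)$.
\item Both $\B$ and $\chit$ are multiplicative under direct products, with the convention $0\cdot\infty=0$.
\item A group with an infinite abelian normal subgroup is acyclic (Cheeger and Gromov \cite{CG}).
\end{itemize}

\begin{lemma}\label{lem:EP}
Let a countable group $G$ act on a contractible simplicial complex $K$, and let $G_S$ be the stabiliser of a simplex $S$. Assume that $\sum_{S\in K/G}\B(G_S)<\infty$, and that $G_S$ fixes $S$ pointwise unless it is acyclic. Then
\[
\B(G)\leq\sum_{S\in K/G}\B(G_S),\qquad \chit(G)=\sum_{S\in K/G}(-1)^{\dim S}\chit(G_S).
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the von Neumann algebra of $G$, so that $b_j^{(2)}(G)=\dim_{\mathcal N}H_j(G;\mathcal N)$. The skeleta of $K$ give a spectral sequence converging to $H_*(G;\mathcal N)$. Its term $E^1_{pq}$ is the sum, over the orbits of $p$-simplices, of the modules $H_q(G_S;\mathcal N)$, with coefficients twisted by the action on the orientation of $S$. Without twist, this module has dimension $b^{(2)}_q(G_S)$. With a twist, it is a direct summand of the untwisted homology of an acyclic subgroup of index two, so it has dimension $0$. We conclude by additivity of the dimension \cite[Theorem 6.7]{Luc}.
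\end{proof}

\subsection{The case of free groups}

\begin{theorem}[\cite{MP}]\label{thm:MP}
Let $Y$ be a compact connected surface with non-empty boundary, and let $\rho$ send a basis of the free group $\pi_1(Y)$ to independent Haar elements of $\SU(N)$. Fix loops $\gamma_1,\ldots,\gamma_\ell$ in $Y$, and consider the worldsheets in $Y$ with this boundary and no closed component.
\begin{enumerate}
\item Each of them has $\B(\Mod(f))<\infty$ and $\chit(\Mod(f))\in\Z$. For each value of $\chi(\Sigma)$, all but finitely many have an acyclic group.
\item For $N$ large, the expectation of $\prod_i\Tr\rho(\gamma_i)$ is a rational function of $N$. Its Laurent series at infinity is the sum of their weights.
\end{enumerate}
\end{theorem}

These are Theorems 1.4 and 1.7 of \cite{MP}. The finiteness is stated there for the classes with $\chit\neq0$, and the form above is what Sections 3 and 4 of that paper prove. Indeed, $\Mod(f)$ acts on a contractible complex of transverse maps, the non-filling cells have acyclic stabilisers, and for given $\chi(\Sigma)$ only finitely many classes have a filling cell. Contractible loops $\gamma_i$ are allowed: such a loop either bounds a disc component, of weight $N$, or gives a central Dehn twist of infinite order. Finally, \cite{MP} deals with $\U(N)$, but a polynomial of degree less than $N$ in the entries and their conjugates has the same integral on $\U(N)$ and on $\SU(N)$.

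\section{The complex of cores}\label{sec:cores}

From now on we fix non-contractible loops $\gamma=(\gamma_1,\ldots,\gamma_\ell)$, $\ell\geq0$, and a hyperbolic metric on $X$.

\subsection{Cutting the target}\label{sec:target}

Given finitely many non-contractible loops, some separating simple closed geodesic has positive geometric intersection number with each of them. It suffices to apply a high power of a pseudo-Anosov map to any essential separating curve. Let $c$ be such a geodesic for $\gamma$, let $|c|$ be its length, and choose a base point $o\in c$. Let $\tau:X\to\mathbb R$ be the signed distance to $c$, and orient $c$ as the boundary of $\{\tau\leq0\}$. For a fixed small $\eps>0$, set
\[
X_1=\{\tau\leq2\eps\},\qquad X_2=\{\tau\geq-2\eps\},\qquad A=X_1\cap X_2,
\]
so that $A$ is a collar of $c$. The groups $\Gamma_i=\pi_1(X_i,o)$ are free, and $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$.

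Each $\gamma_i$ is conjugate to an alternating product, of positive even length, of elements of $\Gamma_1\setminus\langle c\rangle$ and $\Gamma_2\setminus\langle c\rangle$. Let $a_1,\ldots,a_n\in\Gamma_1$ and $b_1,\ldots,b_n\in\Gamma_2$ be all the factors that occur, with $n=0$ if $\ell=0$. A homotopy of $\gamma$ does not affect our statements. We thus assume that $\gamma$ is a smooth immersion which meets $A$ only in $2n$ crossings, each along the geodesic normal to $c$ at $o$. The $2n$ intervals that form $\gamma^{-1}(A)$ are called \emph{gates}. The complementary intervals spell the $a_j$ and the $b_j$, and are called \emph{$a$-segments} and \emph{$b$-segments}. We denote by $\kappa$ the total absolute geodesic curvature of $\gamma$.

In the universal cover $\HH$ of $X$, a component of the preimage of $X_i$ is a \emph{tile} of type $i$, and a component of the preimage of $A$ is a \emph{strip}. Tiles and strips are convex, and two distinct tiles are disjoint or meet in a strip. A non-trivial element of $\Gamma$ that preserves a closed convex set has its axis in that set. Hence such an element preserves at most one strip, and this strip lies in every tile that it preserves. For the same reason, a non-abelian subgroup preserves at most one tile.

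Fix a worldsheet $(\Sigma,f)\in\W(\gamma)$. We lift the maps in the class $f$ to maps from the universal covers of the components of $\Sigma$ to $\HH$, with fixed boundary values and equivariant under fixed homomorphisms. Each map has exactly one such lift; for a closed component, this is because a non-abelian subgroup of $\Gamma$ has trivial centraliser. Any two equivariant maps with these boundary values are joined by their geodesic homotopy. In particular, the class $f$ is a contractible space.

\subsection{Definition of the complex}

The \emph{frontier} of a subsurface is its topological boundary in $\Sigma$.

\begin{definition}\label{def:core}
A \emph{core} of $(\Sigma,f)$ is a compact subsurface $C\subset\Sigma$, possibly empty, such that:
\begin{enumerate}
\item its frontier is a properly embedded $1$-manifold, with one endpoint in the interior of each gate and no other endpoint;
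\item some map in the class $f$ sends $C$ into $X_1$ and $\Sigma\setminus C$ into $X_2$;
\item no closed curve of its frontier has contractible image;
\item no component of $C$ is an annulus disjoint from $\partial\Sigma$.
\end{enumerate}
Isotopies of cores may slide the endpoints inside the gates. A \emph{compressing curve} is a non-contractible simple closed curve in $\Sigma$ with contractible image.
\end{definition}

\begin{lemma}\label{lem:adapted}
Let $C_0\subset\cdots\subset C_k$ be cores with disjoint frontiers. There is a map in the class $f$ that sends $C_0$ into $X_1$, $C_k\setminus C_0$ into $A$, and $\Sigma\setminus C_k$ into $X_2$. We call such a map \emph{adapted}. The strip or tile that receives a given lift of a frontier component, or of a region between the frontiers, is the same for all adapted maps.
\end{lemma}

\begin{proof}
A lifted frontier component determines its strip. For an arc, it is the strip containing the images of the endpoints. For a closed curve, it is the strip preserved by the image of the stabiliser, which is non-trivial by (3). A lifted component of $C_i$ or of its complement then determines its tile. This is the tile of the correct type that contains the strips of its frontier or, if the frontier is empty, the only tile preserved by the image of its fundamental group.

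Let $W$ be a lifted component of the closure of $C_i\setminus C_{i-1}$. It lies in a lifted component of $C_i$, with tile $T_1$, and in a lifted component of the closure of $\Sigma\setminus C_{i-1}$, with tile $T_2$. The image of the stabiliser of $W$ preserves both tiles, so the frontier of $W$ is not empty. By the description above, the strip of each frontier component of $W$ lies in $T_1$ and in $T_2$, and so equals $T_1\cap T_2$. We map the frontiers equivariantly into their strips, and extend over the regions using the contractibility of tiles and strips.
\end{proof}

A \emph{diagram} $x$ consists of $n$ abstract oriented arcs and of finitely many unlabelled oriented circles. The arcs match the gates where an $a$-segment ends with the gates where an $a$-segment starts. Each arc carries an integer and each circle a non-zero integer, called its \emph{winding number}. Let $\X_D$ be the set of diagrams whose winding numbers all lie in $[-D,D]$. The frontier of a core $C$, oriented as the boundary of $C$ and mapped to $A$ by an adapted map, gives a diagram after projection onto $c$. By Lemma \ref{lem:adapted}, this diagram depends only on the isotopy class of $C$.

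\begin{definition}
Two isotopy classes of cores or of compressing curves are \emph{compatible} if they have representatives whose frontiers (or curves) are disjoint, and which are nested if both are cores. The vertices of the complex $K_D(f)$ are the classes of compressing curves and the classes of cores with diagram in $\X_D$. Its simplices are the finite sets of pairwise compatible vertices.
\end{definition}

The group $\Mod(f)$ acts on $K_D(f)$. Here is the main result of this section. Note that its bound does not depend on $f$.

\begin{theorem}\label{thm:contractible}
If $D>2(2\pi|\chi(\Sigma)|+\kappa)/(\eps|c|)$, then $K_D(f)$ is contractible.
\end{theorem}

We first check that simplices can be drawn on $\Sigma$ in a consistent way.

\begin{lemma}\label{lem:reps}
Any finite set of vertices has representatives such that compatible vertices have disjoint frontiers or curves, and compatible cores are nested. For a simplex made of cores, such a system of representatives is unique up to isotopy.
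\end{lemma}

\begin{proof}
Give $\Sigma$ a hyperbolic metric in which gates and segments are geodesics meeting at right angles. A frontier arc joins two different gates. It is not parallel to a segment, since $a_j,b_j\notin\langle c\rangle$. Every frontier component and every compressing curve is therefore isotopic to a unique closed geodesic, or to a unique geodesic arc orthogonal to the gates. A disjoint system of such curves and arcs can be isotoped so that each family of parallel components lies in a thin band around its geodesic; see \cite[Chapter 1]{FM}.

By (1) and (4), a core $C$ has no component inside such a band. Straightening its frontier thus turns its interior into an open set $C^*$ bounded by geodesics, and $C\subset C'$ implies $C^*\subset C'^*$. Represent $C$ by the set of points of $C^*$ at distance at least $\delta(C)$ from the frontier of $C^*$, where the numbers $\delta(C)>0$ are small and strictly decreasing with respect to inclusion. Represent compressing curves by geodesics; by (3), these are not frontier geodesics. This proves the first assertion.

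For the second one, consider nested cores and a band. The part of each core that lies in the band is attached to one or both of its sides. Starting from a side, one must therefore meet the frontiers of the cores containing that side in increasing order. This determines the system in each band, hence everywhere.
\end{proof}

\subsection{Harmonic maps}

For every smooth metric $\sigma$ on $\Sigma$, the class $f$ contains a unique minimiser $f_\sigma$ of the Dirichlet energy. It is harmonic and smooth up to the boundary \cite{ES,Har,Ham}. Its Jacobi operator is positive definite, because of the boundary condition or of the non-abelian image. Hence $f_\sigma$ depends continuously on $\sigma$, from the $C^\infty$ to the $C^1$ topology \cite{EL}.

The next bound is classical for closed surfaces. Families of harmonic maps were used to obtain families of surfaces of bounded area by Hass, Thompson and Thurston \cite{HTT}.

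\begin{lemma}\label{lem:area}
For every metric $\sigma$, the Jacobian $J$ of $f_\sigma$ satisfies $\int_\Sigma|J|\,d\mathrm{vol}_\sigma\leq2\pi|\chi(\Sigma)|+\kappa$.
\end{lemma}

\begin{proof}
For $\delta>0$, the graph $(\mathrm{id},f_\sigma)$ is a harmonic embedding of $(\Sigma,\sigma)$ into $(\Sigma,\delta\sigma)\times X$. Its area density is $m_\delta=(\delta^2+\delta|df_\sigma|^2+J^2)^{1/2}$. Its second fundamental form has zero trace with respect to $\sigma$. By the Gauss equation, the induced curvature is at most the ambient sectional curvature $(\delta K_\sigma-J^2)/m_\delta^2$, where $K_\sigma$ is the curvature of $\sigma$. The Gauss--Bonnet formula gives
\[
\int_\Sigma\frac{J^2}{m_\delta}\,d\mathrm{vol}_\sigma\leq-2\pi\chi(\Sigma)+\int_\Sigma\frac{\delta}{m_\delta}K_\sigma\,d\mathrm{vol}_\sigma+\kappa_\delta,
\]
where $\kappa_\delta$ is the total absolute curvature of the boundary in the ambient space. Let $\delta\to0$. Since $\gamma$ is an immersion, $\kappa_\delta\to\kappa$. The function $\delta/m_\delta\leq1$ tends to $0$ wherever $df_\sigma\neq0$. This holds almost everywhere, because $f_\sigma$ is real analytic in isothermal coordinates and is not constant on any component. The left-hand side increases to $\int|J|$.
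\end{proof}

We now extract vertices from level sets. Let $h$ be a smooth map in the class $f$, and let $r\in(-2\eps,-\eps)$ be a regular value of $\tau\circ h$. The subsurface $C_r=\{\tau\circ h\leq r\}$ satisfies conditions (1) and (2) of Definition \ref{def:core}. If its frontier contains compressing curves, we say that the level $r$ \emph{produces} each of them.

Otherwise, every frontier curve with contractible image bounds a disc. Erase these curves, by assigning each maximal disc to the side that surrounds it. Then delete the components that are annuli disjoint from $\partial\Sigma$. The lifted boundary of each of these discs and annuli is mapped into a single strip. They can thus be mapped into $A$ without changing the class $f$, and (2) is preserved. The result is a core, and we say that $r$ \emph{produces} this core.

\begin{lemma}\label{lem:levels}
The curves and cores produced by the regular levels of one map $h$ are pairwise compatible. If a core $C$ contains $C_r$ in its interior, then it is compatible with whatever $r$ produces.
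\end{lemma}

\begin{proof}
The two simplifications only remove frontier components, and they leave cores unchanged. So it suffices to check that they preserve an inclusion $C\subset C'$ between subsurfaces with disjoint frontiers. Consider the maximal discs bounded by curves of either frontier. The first step changes nothing outside them. Afterwards, each of these discs belongs to $C$, or to $C'$, exactly when its immediate surroundings do. The inclusion is thus preserved. In the second step, a component of $C$ inside a deleted annulus of $C'$ is bounded by non-contractible curves, so it is an annulus and is deleted too.
\end{proof}

Conversely, a harmonic map can be made to respect prescribed vertices.

\begin{lemma}[Stretching lemma]\label{lem:stretch}
Let $Q$ be a finite subcomplex of $K_D(f)$ with $m$ vertices, and let $\eta>0$. There is a continuous family of metrics $(\sigma_\xi)_{\xi\in Q}$, with harmonic maps $h_\xi$, such that the following holds whenever the barycentric coordinate $\xi_v$ is at least $1/(4m)$.
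\begin{enumerate}
\item If $v$ is a compressing curve, it has a representative whose image under $h_\xi$ has length at most $\eta$.
\item If $v$ is a core, it has a representative whose interior contains $\{\tau\circ h_\xi<-\eps\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the metrics.} Choose representatives by Lemma \ref{lem:reps}. After an isotopy, all endpoints of arcs lie where $|\tau\circ\gamma|<\eps/2$. Thicken each frontier component or curve $\alpha$ of each vertex into a thin band, foliated by parallel copies $\alpha_t$, $t\in[0,1]$. The bands that belong to one simplex can be taken disjoint. Fix a metric $\sigma_0$ and a smooth function $\varphi\geq0$ with support in $(0,1)$, equal to $1$ on $[\frac13,\frac23]$. For a large number $R$, set
\[
\sigma_\xi=\sigma_0+\sum_v\ \sum_{\text{bands of }v}\big(R\,\xi_v\,\varphi(t)\big)^2dt^2 .
\]

\emph{Step 2: almost shortest leaves.} Consider a band of a vertex with $\xi_v>0$, and put $a(t)=R\xi_v\varphi(t)$. Let $s$ be the $\sigma_0$-arclength along the leaves and $|\alpha_t|$ their $\sigma_0$-length. Let $\nu$ be the field normal to the leaves with $dt(\nu)=1$, and let $b$ be its $\sigma_0$-norm. The $\sigma_\xi$-energy of a map $h$ on the band is
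\begin{equation}\label{eq:energy}
\frac12\iint\Big(\sqrt{a^2+b^2}\,|\partial_sh|^2+\frac{|\partial_\nu h|^2}{\sqrt{a^2+b^2}}\Big)ds\,dt\ \geq\ \frac12\int_0^1a(t)\frac{\mathrm{length}(h\circ\alpha_t)^2}{|\alpha_t|}\,dt .
\end{equation}
Let $L_t$ be the minimal length in the homotopy class of $f\circ\alpha_t$, with fixed endpoints in the case of an arc. For each simplex of $Q$, fix a smooth map in the class $f$ that restricts, on every leaf of every band of that simplex, to a shortest geodesic with constant speed. For a compressing curve this means a constant map. Use the map attached to the support of $\xi$ as a competitor. By the left-hand side of \eqref{eq:energy}, its total energy is $\frac12\sum\int aL_t^2/|\alpha_t|\,dt+O(1)$, uniformly in $R$ and $\xi$, where the sum is over the bands of the support. Since $h_\xi$ minimises the energy,
\[
\sum\int_0^1a(t)\,\frac{\mathrm{length}(h_\xi\circ\alpha_t)^2-L_t^2}{|\alpha_t|}\,dt=O(1).
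\]
All integrands are non-negative. Let $0<\eta'\leq\eta$. If $R$ is large enough, every band of a vertex with $\xi_v\geq1/(4m)$ contains a leaf whose image has length at most $L_t+\eta'$. This proves (1).

\emph{Step 3: convexity.} Let $v$ be a core, and let $C$ be its representative bounded by these leaves. If $\eta'$ is small enough, each lifted leaf is mapped within distance $\eps$ of the axis of its strip. For a closed leaf, this holds because the displacement of a hyperbolic isometry increases strictly with the distance to its axis. For an arc, the image stays close to the geodesic joining its endpoints, and this geodesic lies within $\eps/2$ of the axis.

Take a lifted component of $\Sigma\setminus C$, with tile $T$. Its whole boundary is mapped into the convex subset $T'$ of $T$ where $\tau\geq-\eps$. Compose $h_\xi$, on this component and equivariantly on its translates, with the nearest-point projection onto $T'$. This does not change the class $f$ and does not increase the energy. By uniqueness of the minimiser, the component is already mapped into $T'$. This proves (2).
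\end{proof}

\subsection{Contractibility}

\begin{proof}[Proof of Theorem \ref{thm:contractible}]
For a metric $\sigma$, call $r\in(-2\eps,-\eps)$ \emph{good} if it is a regular value of $\tau\circ f_\sigma$ and if the restriction of $f_\sigma$ to the level set has length at most $D|c|$. By the coarea formula, the integral of this length over $r$ is at most $\int|J|$. By Lemma \ref{lem:area}, Sard's theorem and the assumption on $D$, the good levels have measure greater than $\eps/2$. The projection $A\to c$ is $1$-Lipschitz, so a good level produces vertices of $K_D(f)$. In particular the complex is not empty.

Let $Q$ be a finite subcomplex with $m\geq1$ vertices. We show that its inclusion is null-homotopic. Apply Lemma \ref{lem:stretch} with $\eta=\eps/(2m)$. The space of metrics is convex, so the family $(\sigma_\xi)$ extends continuously to the cone $\widehat Q$ over $Q$.

For each $\xi\in\widehat Q$, choose a good level $r_\xi$ and a vertex $v_\xi$ that it produces. If $\xi\in Q$, we also ask that $r_\xi$ avoid the values of $\tau\circ h_\xi$ on the curves given by Lemma \ref{lem:stretch}(1). This excludes a set of measure at most $\eps/2$. By Lemmas \ref{lem:levels} and \ref{lem:stretch},
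\begin{equation}\label{eq:compatible}
v_\xi\text{ is compatible with every vertex $v$ such that }\xi_v\geq1/(4m)\qquad(\xi\in Q).
\end{equation}
On a neighbourhood $U_\xi$ of $\xi$, the level $r_\xi$ stays regular and its sublevel set moves by an isotopy, so it still produces $v_\xi$. If $\xi\notin Q$, take $U_\xi$ disjoint from $Q$. If $\xi\in Q$, take it so small that the barycentric coordinates vary by less than $1/(4m)$ on $U_\xi\cap Q$.

By Lemma \ref{lem:levels}, the vertices attached to sets $U_\xi$ with a common point span a simplex. A partition of unity subordinate to a finite subcover thus defines a continuous map $\Phi:\widehat Q\to K_D(f)$. For $\xi\in Q$, it follows from \eqref{eq:compatible} that the support of $\Phi(\xi)$ and the vertices $v$ with $\xi_v>1/(2m)$ together span a simplex. Hence $\Phi|_Q$ is linearly homotopic to the map whose coordinates are proportional to $(\xi_v-1/(2m))_+$. That map is linearly homotopic to the inclusion. Since $\Phi|_Q$ extends to the cone, the inclusion is null-homotopic. All homotopy groups of $K_D(f)$ therefore vanish.
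\end{proof}

\begin{lemma}\label{lem:twists}
If a simplex of $K_D(f)$ contains a compressing curve, its stabiliser in $\Mod(f)$ is acyclic.
\end{lemma}

\begin{proof}
The Dehn twists about the compressing curves of the simplex preserve $f$, since $X$ is aspherical, and they fix each of its vertices. They generate an infinite abelian normal subgroup of the stabiliser.
\end{proof}

\begin{corollary}\label{cor:closed}
A closed connected worldsheet in $X_1$ or in $X_2$ has an acyclic group.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:adapted} and the convexity of tiles, the group does not change if we view the worldsheet in $X$. Choose a separating geodesic $c'$ that has positive intersection number with $c$ and with some loop in the image of $f$. Form the complex with $c'$ in place of $c$. No non-trivial power of $c'$ is homotopic into $X_i$, so a core would have empty frontier. This is impossible, as $f$ cannot be homotoped away from $c'$. All vertices are thus compressing curves, and we apply Theorem \ref{thm:contractible} with Lemmas \ref{lem:twists} and \ref{lem:EP}.
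\end{proof}

\section{Enumeration of worldsheets}\label{sec:enum}

It remains to count the simplices made of cores. In this section we replace $\gamma$ by homotopic loops that stay at $o$ during each gate, by collapsing $A$ onto $c$. This changes neither the cores nor the groups.

\subsection{Pieces and stacks}

For a diagram $x$, fix a model $S_x$ of its arcs and circles. It has a \emph{standard map} to $c$, which is based at $o$, has constant speed on each component and has the prescribed winding numbers. If $x$ has $r_k$ circles of winding number $k$, set
\[
z_x=\prod_{k\neq0}|k|^{r_k}\,r_k!\,.
\]
By joining paths at the gates we form three families of loops. We write:
\begin{itemize}
\item $\W_1(x)$ for the worldsheets in $X_1$ bounded by the $a$-segments and $S_x$;
\item $\W_0(x,y)$ for the worldsheets in $A$ bounded by $S_x$ reversed and $S_y$;
\item $\W_2(x)$ for the worldsheets in $X_2$ bounded by $S_x$ reversed and the $b$-segments.
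\end{itemize}
We call these worldsheets \emph{pieces}, and we denote the three sums of weights by $v_1(x)$, $\G(x,y)$ and $v_2(x)$. A piece in $A$ has no closed component. The other pieces have an acyclic group as soon as they have one, by Corollary \ref{cor:closed}. Theorem \ref{thm:MP} therefore applies to the three sums.

A \emph{cup} is an annular component of a piece in $\W_1(y)$ or $\W_0(x,y)$ bounded by two circles of $y$. A \emph{cap} is an annular component of a piece in $\W_0(x,y)$ bounded by two circles of $x$. Two oriented boundary circles can bound an annulus only if their winding numbers are $k$ and $-k$ for some $k$. There are then exactly $|k|$ such annuli, in $X_1$ as in $A$, and their groups are trivial. Indeed, the homotopy classes are indexed by the centraliser $\langle c\rangle$ of $c^k$, on which the Dehn twist acts as a translation by $c^{\pm k}$.

A piece has at most $n$ disc components, so its Euler characteristic is at most $n$. For $W\in\W_0(x,y)$, equality holds exactly when $W$ consists of annuli bounded by circles and of $n$ discs, each bounded by one arc of $x$ and one arc of $y$. If moreover $W$ has no cup and no cap, we call it a \emph{product}. Products exist only for $x=y$, and their total weight is $z_xN^n$.

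\begin{lemma}\label{lem:gram}
On any finite set of diagrams, the matrix $N^{-n}\G$ converges to a positive definite matrix as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $(Z_k)_{k\geq1}$ be independent centred complex Gaussian variables with $\E Z_k^2=0$ and $\E|Z_k|^2=k$. Set $Z_{-k}=\overline{Z_k}$ and $Z_x=\prod_kZ_k^{r_k}$. By the description above and Wick's formula, the limit of $N^{-n}\G(x,y)$ is $\E[\overline{Z_x}Z_y]$ if $x$ and $y$ have the same arcs with the same winding numbers, and $0$ otherwise. Distinct monomials $Z_x$ are linearly independent.
\end{proof}

Fix $D$. A \emph{stack} is a sequence of diagrams $x_0,\ldots,x_k\in\X_D$, $k\geq0$, together with pieces
\[
W_0\in\W_1(x_0),\qquad W_i\in\W_0(x_{i-1},x_i)\quad(1\leq i\leq k),\qquad W_{k+1}\in\W_2(x_k),
\]
such that $W_0,\ldots,W_k$ have no cup and none of $W_1,\ldots,W_k$ is a product. Its weight is
\begin{equation}\label{eq:stack}
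(-1)^k\,\prod_{i=0}^{k+1}\omega(W_i)\ \prod_{i=0}^k\big(z_{x_i}N^n\big)^{-1}.
\end{equation}
Gluing the pieces gives a surface $\Sigma$ mapped to $X$ with boundary $\gamma$, and subsurfaces $C_i=W_0\cup\cdots\cup W_i$. Since $\chi(S_x)=n$, the exponent of $N$ in \eqref{eq:stack} is $\chi(\Sigma)$, and $\chi(\Sigma)\leq\chi(C_k)$.

\begin{lemma}\label{lem:stacks}
In a stack, no $C_i$ has a cup, and the pairs $(\chi(C_i),\text{number of circles of }x_i)$ decrease strictly in lexicographic order. For every $p$, only finitely many sequences $(x_0,\ldots,x_k)$ are possible if $\chi(C_k)\geq-p$.
\end{lemma}

\begin{proof}
A component of $C_{i-1}$ inside a cup of $C_i$ is bounded by non-contractible curves, so it is a cup. By induction, a cup of $C_i$ would be a cup of $W_i$, which is excluded. Next, $\chi(C_i)=\chi(C_{i-1})+\chi(W_i)-n\leq\chi(C_{i-1})$. In case of equality $W_i$ has a cap and no cup, so $x_i$ has fewer circles than $x_{i-1}$.

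Consider a component of $C_i$ that has $j$ circles of $x_i$ in its boundary. If it meets $\partial\Sigma$, which happens for at most $n$ components, its Euler characteristic is at most $1-j$. Otherwise it is neither a disc nor an annulus, and its Euler characteristic is at most $-j/3$. So $x_i$ has at most $3(n+p)$ circles. This bounds both $k$ and the number of possible diagrams.
\end{proof}

Together with Theorem \ref{thm:MP}, this shows that only finitely many stacks with $\chi(\Sigma)\geq-p$ have no piece with an acyclic group.

\subsection{From simplices to stacks and back}

\begin{lemma}\label{lem:abelian}
If the surface glued from a stack has a closed component with abelian image, then one of the pieces has an acyclic group.
\end{lemma}

\begin{proof}
This closed component is not a component of a piece, so it contains circles of the diagrams. Let $i$ be minimal such that $C_i$ meets it, and let $Y$ be a component of the intersection. Then $Y$ is a component of $W_i$ bounded by circles of $x_i$, with winding numbers $k_1,\ldots,k_j$. It is not a cup, so $\chi(Y)<0$. Since the image is cyclic, the whole lifted boundary of $Y$ is mapped into one strip, and we may homotope $Y$ into $c$ relative to its boundary.

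The homotopy classes of maps $Y\to c$ relative to $\partial Y$ form a torsor under $H^1(Y,\partial Y;\Z)$. Let $e_s$ be the image, under the coboundary $H^0(\partial Y;\Z)\to H^1(Y,\partial Y;\Z)$, of the indicator function of the $s$-th boundary circle. Then $\sum_se_s=0$. The Dehn twist $T_s$ about that circle adds $k_se_s$, up to a sign independent of $s$. With $P=k_1\cdots k_j$, the product $\prod_sT_s^{P/k_s}$ thus preserves the homotopy class. It is central, and it has infinite order because $\chi(Y)<0$.
\end{proof}

Every other stack glues to a worldsheet $(\Sigma,f)\in\W(\gamma)$. By Lemma \ref{lem:stacks}, the $C_i$ are pairwise non-isotopic cores, so they form a $k$-simplex $S$ of $K_D(f)$. We say that the stack \emph{lies over} the $\Mod(f)$-orbit of $S$.

\begin{lemma}[Gluing lemma]\label{lem:gluing}
Let $S$ be a simplex of $K_D(f)$ made of cores, with diagrams $x_0,\ldots,x_k$ in increasing order of the cores and with stabiliser $G_S$. There is a $G_S$-set of cardinality $z=\prod_iz_{x_i}$ whose orbits are in bijection with the stacks lying over $S$. The stabiliser of a point is isomorphic to the product of the groups of the pieces of the corresponding stack.
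\end{lemma}

\begin{proof}
Choose nested representatives $C_0\subset\cdots\subset C_k$. Let $\mathcal D$ be the group of orientation-preserving diffeomorphisms of $\Sigma$ that fix $\partial\Sigma$ and preserve each $C_i$. For surfaces other than the sphere and the torus, the groups of diffeomorphisms relative to the boundary have contractible components. So do the spaces of unparametrised non-contractible simple closed curves, and of simple arcs with fixed endpoints \cite{EE,ESc,Gra}. It follows that $\mathcal D$ has contractible components and that $\pi_0\mathcal D$ embeds in $\Mod(\Sigma)$. By Lemma \ref{lem:reps}, the image is the stabiliser of the isotopy classes of the $C_i$.

Let $\mathcal E$ be the space of pairs $(\phi,h)$ of the following kind. The datum $\phi$ identifies each $S_{x_i}$ with the frontier of $C_i$, respecting orientations and gates. The map $h$ is adapted, its class lies in the $\mathcal D$-orbit of $f$, and $h\circ\phi$ is standard. We compute the homotopy quotient $\mathcal E/\!\!/\mathcal D$ in two ways.

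First consider the part $\mathcal E_f$ where $h$ is in the class $f$, and replace $h$ by its lift. There are $\prod_jr_j!$ ways to match the circles of a diagram with frontier curves of the same winding numbers. Given the parametrisation of a curve of winding number $j$, the lifts of the standard map to its strip form a torsor under $\Z$, and a full rotation of the parametrisation shifts the lift by $j$. The choices for this curve thus form a space with $|j|$ contractible components. The choices for an arc form a contractible space. So do the extensions over the regions, by Lemma \ref{lem:adapted} and convexity. Hence $\mathcal E_f$ has $z$ components, all contractible. The components of $\mathcal E/\!\!/\mathcal D$ therefore correspond to the orbits of $G_S$ on $\pi_0\mathcal E_f$, and their fundamental groups are the stabilisers.

On the other hand, by isotopy extension, the space of identifications $\phi$ is a finite union of open orbits of $\mathcal D$. The stabiliser of $\phi$ is, up to homotopy equivalence, the product of the diffeomorphism groups of the $k+2$ regions relative to their boundaries. The maps $h$ that go with $\phi$ are tuples of maps on these regions with prescribed boundary values, and each homotopy class of such tuples is contractible. The components of $\mathcal E/\!\!/\mathcal D$ thus also correspond to the sequences of pieces that glue to $(\Sigma,f,S)$, and their fundamental groups are the products of the groups of the pieces. These sequences are stacks: a cup would violate Definition \ref{def:core}(4), and a product would make two cores isotopic.
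\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Fix $p$, and take $D$ so large that Theorem \ref{thm:contractible} applies whenever $\chi(\Sigma)\geq-p$. In Lemma \ref{lem:gluing}, the indices of the stabilisers of the different orbits add up to $z$. Therefore
\begin{equation}\label{eq:GS}
\B(G_S)=\frac1z\sum_{\text{stacks over }S}\ \prod_i\B(\Mod(W_i)),\qquad
\chit(G_S)=\frac1z\sum_{\text{stacks over }S}\ \prod_i\chit(\Mod(W_i)).
\end{equation}
So $\B(G_S)$ is finite and $\chit(G_S)$ is rational. By Lemma \ref{lem:twists} and the remark after Lemma \ref{lem:stacks}, the worldsheets with $\chi(\Sigma)\geq-p$ have, all together, finitely many orbits of simplices whose stabiliser is not acyclic. A simplex of cores is totally ordered, so its stabiliser fixes it pointwise. We conclude with Lemma \ref{lem:EP}.
\end{proof}

\subsection{Inverting the Gram matrix}

We now sum over stacks. The vector $w$ below plays the role of a weighting in Leinster's theory of Euler characteristics of categories \cite{Lei}.

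\begin{proposition}\label{prop:w}
For every $D$, there are formal Laurent series $(w_x)_{x\in\X_D}$ in $1/N$ with the following properties.
\begin{enumerate}
\item For every $q$, all but finitely many of them are $O(N^{-q})$.
\item For every $y\in\X_D$, we have $\sum_xw_x\G(x,y)=v_1(y)$.
\item For every $p$, if $D$ is large enough in terms of $p$, then
\[
\sum_xw_xv_2(x)=\sum_{(\Sigma,f)\in\W(\gamma)}\omega(\Sigma,f)+O(N^{-p}).
\]
\end{enumerate}
If $\ell=0$, then (3) remains true when restricted to the diagrams whose winding numbers add up to $d$ and to the maps of degree $d$.
\end{proposition}

\begin{proof}
All matrices are indexed by $\X_D$. Let $v_1^\circ$ and $\G^\circ$ be the parts of $v_1$ and $\G$ that come from pieces without cups. Write $\G^\circ=\Delta+M$, where $\Delta=\mathrm{diag}(z_xN^n)$ is the contribution of the products. Define the row vector
\[
w=\sum_{k\geq0}(-1)^k\,v_1^\circ\,(\Delta^{-1}M)^k\Delta^{-1}.
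\]
It is a sum over sequences $(W_0,\ldots,W_k)$ as in a stack, and the exponent of $N$ in a term is $\chi(C_k)-n$. The proof of Lemma \ref{lem:stacks} does not involve $W_{k+1}$. It shows that finitely many terms contribute up to any given order, which gives (1).

By telescoping, $w\G^\circ=v_1^\circ$. Let $P$ run over the sets of disjoint pairs of circles of $S_y$ with opposite winding numbers $\pm k$, and let $t(P)$ be the product of the corresponding $|k|$. Sorting the pieces according to their cups gives
\[
v_1(y)=\sum_Pt(P)\,v_1^\circ(y\setminus P),\qquad \G(x,y)=\sum_Pt(P)\,\G^\circ(x,y\setminus P),
\]
and (2) follows.

Finally, $\sum_xw_xv_2(x)$ is the sum of the weights \eqref{eq:stack} of all stacks. Those that do not glue to a worldsheet have weight zero, by Lemma \ref{lem:abelian}. By \eqref{eq:GS}, those lying over the orbit of $S$ have total weight $(-1)^{\dim S}\chit(G_S)N^{\chi(\Sigma)}$. If $\chi(\Sigma)\geq-p$ and $D$ is large, the sum over the orbits is $\omega(\Sigma,f)$, by Theorem \ref{thm:contractible} and Lemmas \ref{lem:twists} and \ref{lem:EP}. This proves (3). When $\ell=0$, the winding numbers of any core add up to $\deg f$, which gives the last assertion.
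\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Cutting the Atiyah--Bott--Goldman measure}

Let $g_i\geq1$ be the genus of $X_i$. Choose standard generators of $\Gamma$ adapted to $c$, so that $c$ is represented in $\Gamma_i$ by the product $R_i$ of $g_i$ commutators of a basis. The relation of $\Gamma$ is $R_1R_2^{-1}$. Let $Q_t$ be the heat kernel of $\SU(N)$. Sengupta's theorem \cite{Sen} states that, for every continuous conjugation-invariant function $F$ on $\SU(N)^{2g}$,
\begin{equation}\label{eq:Sengupta}
\zeta_N\,\E[F]=\lim_{t\to0}\int_{\SU(N)^{2g}}F\cdot Q_t(R_1R_2^{-1}),
\end{equation}
where the integral is with respect to the Haar probability measure.

Let $\mathcal I$ be the set of maps $I$ from the gates to $\{1,\ldots,N\}$. For $u,u'\in\mathbb C^{\mathcal I}$, write $u\cdot u'=\sum_Iu(I)u'(I)$. If $e$ is a segment or an arc that goes from the gate $e^-$ to the gate $e^+$, and $H$ is a matrix, write $H[e]$ for the function $I\mapsto H_{I(e^-),I(e^+)}$. Expanding the traces gives
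\[
\prod_{i=1}^\ell\Tr\rho(\gamma_i)=F_1\cdot F_2,\qquad F_1=\prod_{j=1}^n\rho(a_j)[a_j],\qquad F_2=\prod_{j=1}^n\rho(b_j)[b_j].
\]
Here $F_i$ is a polynomial map from $\SU(N)^{2g_i}$ to $\mathbb C^{\mathcal I}$. Let $\psi_i$ be the push-forward under $R_i$ of the vector-valued measure with density $F_i$. By Proposition \ref{prop:fourier} in the appendix, $\psi_i$ has a density in $L^2(\SU(N);\mathbb C^{\mathcal I})$, which we also call $\psi_i$. Since the heat semigroup is strongly continuous on $L^2$, \eqref{eq:Sengupta} becomes
\begin{equation}\label{eq:pairing}
\zeta_N\,\E\Big[\prod_{i=1}^\ell\Tr\rho(\gamma_i)\Big]=\int_{\SU(N)}\psi_1\cdot\psi_2 .
\end{equation}

To a diagram $x$, with winding numbers $k_e$, we attach the function
\[
p_x(U)=\prod_{\text{arcs }e}U^{k_e}[e]\ \prod_{\text{circles }e}\Tr(U^{k_e})\in\mathbb C^{\mathcal I},\qquad U\in\SU(N).
\]
Summing over $I$ joins the paths at the gates, and complex conjugation reverses the arcs and circles. By Theorem \ref{thm:MP}, for fixed $x,y$ and large $N$,
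\begin{equation}\label{eq:three}
\int\psi_1\cdot p_y=v_1(y),\qquad\int\overline{p_x}\cdot p_y=\G(x,y),\qquad\int\overline{p_x}\cdot\psi_2=v_2(x),
\end{equation}
where we identify a rational function with its Laurent series.

As in \cite{LM}, we encode a highest weight $\lambda$ by two partitions $\alpha$ and $\beta$, which record its parts above and below $\lambda_{\lfloor(N+1)/2\rfloor}$. Its \emph{size} is
\[
\|\lambda\|=|\alpha|+|\beta|=\sum_{j=1}^{N-1}\min(j,N-j)\,(\lambda_j-\lambda_{j+1}).
\]
Let $\Pi_D$ be the orthogonal projection onto the span of the matrix coefficients of the representations of size at most $D$. These coefficients are polynomials of degree at most $D$ in the entries of $U$ and $U^{-1}$.

The function $\psi_1$ is equivariant under conjugation by $\U(N)$, with the same transformation rule as the $\overline{p_x}$. Hence so is $\Pi_D\psi_1$, and by averaging it is given by an equivariant polynomial of degree at most $D$. By the first fundamental theorem of invariant theory \cite{Pro},
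\begin{equation}\label{eq:span}
\Pi_D\psi_1\in\mathrm{span}\Big\{\overline{p_x}\ :\ \sum_e|k_e|\leq D\Big\}.
\end{equation}
The diagrams in \eqref{eq:span} form a finite subset of $\X_D$ that does not depend on $N$.

\subsection{Topological expansions}

\begin{proof}[Proof of Theorems \ref{thm:pf} and \ref{thm:wilson}]
We first show that, for all $\ell\geq0$,
\begin{equation}\label{eq:all}
\zeta_N\,\E\Big[\prod_{i=1}^\ell\Tr\rho(\gamma_i)\Big]\sim\sum_{(\Sigma,f)\in\W(\gamma)}\omega(\Sigma,f).
\end{equation}
Fix $p$. By Proposition \ref{prop:fourier}, there is an integer $C\geq0$ such that $\|\psi_2\|=O(N^C)$, and $\|\psi_1-\Pi_D\psi_1\|=O(N^{-p-C})$ for all large $D$. Fix such a $D$, for which Proposition \ref{prop:w}(3) also holds. Put $q=p+C+n$, and let $w'_x$ be the Laurent polynomial obtained from $w_x$ by keeping the exponents greater than $-q$. Let $\mathcal Y\subset\X_D$ be a finite set that contains the support of $w'$ and the diagrams of \eqref{eq:span}. We estimate
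\[
\theta=\psi_1-\sum_xw'_x\,\overline{p_x}.
\]

By \eqref{eq:span}, the component of $\theta$ orthogonal to the span of $(\overline{p_y})_{y\in\mathcal Y}$ has norm $O(N^{-p-C})$. All entries of $\G$ have degree at most $n$ in $N$. By \eqref{eq:three} and Proposition \ref{prop:w}(2), the inner product of $\theta$ with $\overline{p_y}$ is therefore
\[
v_1(y)-\sum_xw'_x\G(x,y)=O(N^{n-q}),\qquad y\in\mathcal Y.
\]
By Lemma \ref{lem:gram}, the Gram matrix of these vectors has an inverse of order $N^{-n}$. The projection of $\theta$ onto their span thus has norm $O(N^{n/2-q})$. Altogether $\|\theta\|=O(N^{-p-C})$, and the Cauchy--Schwarz inequality gives
\[
\int\psi_1\cdot\psi_2=\sum_xw'_xv_2(x)+O(N^{-p}).
\]
Each $v_2(x)$ has degree at most $n$. The Laurent series of the finite sum on the right therefore agrees with $\sum_xw_xv_2(x)$ up to $O(N^{n-q})$. Now \eqref{eq:all} follows from \eqref{eq:pairing} and Proposition \ref{prop:w}(3).

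For $\ell=0$, \eqref{eq:all} is the first expansion of Theorem \ref{thm:pf}. The group of a disjoint union of $j$ copies of a closed connected worldsheet is $\Mod(f)\wr\mathfrak S_j$, so this union has weight $\omega(\Sigma,f)^j/j!$. The second expansion follows by the exponential formula. For general $\ell$, a worldsheet is the disjoint union of its closed part and of a worldsheet with no closed component, and the weights multiply. Dividing \eqref{eq:all} by $\zeta_N$ proves Theorem \ref{thm:wilson}.

It remains to separate the degrees when $\ell=0$. In that case $\psi_i=\sum_\lambda d_\lambda^{1-2g_i}\chi_\lambda$, by the Frobenius formula. Project $\theta$ onto the functions that are multiplied by $\upsilon^{-d}$ when $U$ is multiplied by an $N$-th root of unity $\upsilon$. For large $N$, this keeps exactly those $\overline{p_x}$, $x\in\mathcal Y$, whose winding numbers add up to $d$. The pairing of the projection of $\psi_1$ with $\psi_2$ is the sum of $d_\lambda^{2-2g}$ over $\sum_j\lambda_j\equiv-d$. Passing to dual representations changes $-d$ into $d$. We conclude as before, using the last assertion of Proposition \ref{prop:w}.
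\end{proof}

\subsection{Volumes and maps of degree one}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
The component of $f$ in $\mathrm{Map}(\Sigma_h,X)$ is aspherical, and its fundamental group is the centraliser of the image of $f_*$. By \cite{EE}, the corresponding component of $\M_h(X)$ is aspherical, and its fundamental group is an extension of $\Mod(f)$ with this centraliser as kernel.

If the image is non-abelian, this group is $\Mod(f)$. These components give the expansion of $\log\zeta_N$, by Theorem \ref{thm:pf}. If the image is infinite cyclic, the group has a normal subgroup $\Z$ and is acyclic. For constant maps the group is $\Gamma\times\Mod(\Sigma_h)$. By the Harer--Zagier formula \cite{HZ}, its Euler characteristic is $(2-2g)B_{2h}/(2h(2h-2))$, where $B_{2h}$ is the Bernoulli number. This matches the classical expansion of the Barnes function,
\[
\log\big(1!\,2!\cdots(N-1)!\big)-e_N\sim\sum_{h\geq2}\frac{B_{2h}}{2h(2h-2)}N^{2-2h},
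\]
a coincidence that is well known in topological string theory \cite{OV}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinch}]
Put $s=2g-2$. For fixed partitions $\alpha,\beta$, the dimension $d_{\alpha,\beta}$ of the corresponding representation is a polynomial in $N$ of degree $|\alpha|+|\beta|$. Theorem \ref{thm:pf} and Lemma \ref{lem:tail} give the identity of formal series
\[
\sum_{\Sigma\text{ closed, connected}}z^{\deg f}\,\omega(\Sigma,f)=\log\sum_{\alpha,\beta}z^{|\alpha|-|\beta|}\,d_{\alpha,\beta}^{-s}.
\]
By a theorem of Edmonds \cite{Edm}, every map $\Sigma_h\to X$ of degree one is homotopic to a pinch, so it is isomorphic to $f_h$. The coefficient of $z$ on the left is thus $\sum_{h\geq g}\chit(\Mod(f_h))N^{2-2h}$. For $(|\alpha|,|\beta|)=(1,0),(2,0),(1,1),(2,1)$, the dimensions are respectively $N$, $N(N\pm1)/2$, $N^2-1$ and $N(N^2\pm N-2)/2$. With $y=1/N$, the coefficient of $z$ on the right is
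\[
y^s+y^{3s}\Big(2^s\sum_\pm\big[(1\pm y-2y^2)^{-s}-(1\pm y)^{-s}\big]+1-(1-y^2)^{-s}\Big)+O(y^{5s}).
\]
This equals $y^s+s(2^{s+2}-1)y^{3s+2}+O(y^{3s+4})$, and $2h-2=3s+2$ means $h=3g-1$.
\end{proof}

\appendix
\section{Decay of Fourier coefficients}

Estimates of the following kind appear in \cite{GLM,Mag,Dah}. We give short proofs of the versions that we need.

\begin{lemma}\label{lem:tail}
The sum $\sum_{\lambda\in\widehat{\SU}(N)}d_\lambda^{-1}$ is bounded as $N\to\infty$. For every $p$, if $D$ is large enough, then $\sum_{\|\lambda\|>D}d_\lambda^{-2}=O(N^{-p})$.
\end{lemma}

\begin{proof}
Put $x_j=\lambda_j-\lambda_{j+1}$ and $j'=\min(j,N-j)$. As in \cite{GLM}, Weyl's formula and the inequality of arithmetic and geometric means give
\[
d_\lambda\geq\prod_{j=1}^{N-1}(1+x_j)^{\nu_j},\qquad\nu_j=\sum_{i\leq j<k}\frac1{k-i}\geq j'\log\frac N{j'}.
\]
For large $N$ we have $\nu_j\geq\max(\log N,j'\log2)\geq2$. Hence $\sum_\lambda d_\lambda^{-1}\leq\prod_j\zeta(\nu_j)$ is bounded. Now fix an integer $J$ and let $\|\lambda\|>D$. If $x_j>0$ for some $j$ with $j'>J$, then $d_\lambda\geq(N/J)^{J\log2}$ for large $N$. Otherwise some $x_j$ is at least $D/(2J^2)$, and $d_\lambda\geq(1+D/(2J^2))^{\log N}$. Choosing first $J$ and then $D$ large gives $d_\lambda\geq N^p$ in both cases.
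\end{proof}

\begin{proposition}\label{prop:fourier}
For large $N$ the measure $\psi_i$ has a density in $L^2$, and $\|\psi_i\|=O(N^C)$ for some constant $C$. For every $p$, if $D$ is large enough, then $\|\psi_i-\Pi_D\psi_i\|=O(N^{-p})$.
\end{proposition}

\begin{proof}
Let $(\pi,V)$ be an irreducible unitary representation of dimension $d$. We write $N^{O(1)}$ for bounds whose exponent depends only on $g$ and on the words $a_j,b_j$. Each coordinate of $F_i$ is a sum of $N^{O(1)}$ monomials of bounded degree. The Fourier coefficient $\int F_i(I)\,\pi(R_i)$ is thus a sum of $N^{O(1)}$ products of $g_i$ matrices of the form
\[
H=\iint m_1(a)\,m_2(b)\,\pi(aba^{-1}b^{-1})\,da\,db,
\]
where $m_1,m_2$ are monomials of bounded degree in the entries and their conjugates. Each $H$ has operator norm at most $1$. We claim that $\|H\|_{\mathrm{HS}}\leq N^{O(1)}d^{-3/2}$.

The map $\Psi(Y)=\int m_1(a)\pi(a)Y\pi(a)^{-1}da$ is a contraction of $\mathrm{End}(V)$ for the Hilbert--Schmidt norm. The monomial $m_1$ is a matrix coefficient of a representation of dimension $N^{O(1)}$. The image of $\Psi$ lies in the sum $E$ of the isotypic components of $\mathrm{End}(V)$ whose type occurs in the dual of that representation. The multiplicity of an irreducible representation $V'$ in $\mathrm{End}(V)$ is that of $V$ in $V\otimes V'$, which is at most $\dim V'$. Hence $r=\dim E\leq N^{O(1)}$.

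Let $(E_j)$ be an orthonormal basis of $E$. The matrix $\sum_jE_jE_j^*$ does not depend on the basis, so it commutes with $\pi$ and equals $(r/d)\,\mathrm{Id}$. Each $E_j$ therefore has operator norm at most $(r/d)^{1/2}$. Moreover,
\[
H=\sum_{j=1}^rE_j\int m_2(b)\,\big\langle\pi(b),\Psi^*E_j\big\rangle\,\pi(b)^{-1}db .
\]
By Schur orthogonality, the scalar function in the integral has $L^2$ norm at most $d^{-1/2}$. By Bessel's inequality, the integral has Hilbert--Schmidt norm at most $d^{-1}$. Thus $\|H\|_{\mathrm{HS}}\leq r^{3/2}d^{-3/2}$, which proves the claim.

In the Plancherel formula, the representation $\pi$ consequently contributes at most $N^{O(1)}d^{-2}$ to $\|\psi_i\|^2$. A representation and its dual have the same size, and we conclude with Lemma \ref{lem:tail}.
\end{proof}

\end{document}
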